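# Del Pezzo surfaces of degree 4 and quadratic twists of Jacobians of genus 2

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a del Pezzo surface of degree 4 over a number field $k$, that is, a smooth surface in $\mathbf P^4_k$ cut out by two quadratic forms $q_1,q_2$. We study the following case of a conjecture of Colliot-Thélène and Sansuc.

**Conjecture 1.1** — *The set $X(k)$ is dense in $X(\mathbf A_k)^{\mathrm{Br}}$.*

Salberger and Skorobogatov [SS91] proved this when $X(k)\neq\varnothing$, so the problem is to produce one rational point. Work of Colliot-Thélène, Salberger, Sansuc and Swinnerton-Dyer does so when $\mathrm{Pic}(X)$ has rank at least 2 (see [Wit07, §3.1]).

The first results in Picard rank 1 assumed Schinzel's hypothesis and the finiteness of Tate–Shafarevich groups of elliptic curves. Swinnerton-Dyer [SD95], and then Colliot-Thélène, Skorobogatov and Swinnerton-Dyer [CSS98], treated general diagonal surfaces. In 2007, Wittenberg [Wit07, Théorème 3.2] obtained the Hasse principle when the quintic $\det(q_1-tq_2)$ has Galois group $\mathfrak A_5$ or $\mathfrak S_5$, and in several other cases where $\mathrm{Br}(X)/\mathrm{Br}(k)=0$. Várilly-Alvarado and Viray [VAV14] added some surfaces with nonconstant Brauer classes.

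Morgan and Skorobogatov [MS] dispensed with Schinzel's hypothesis by assuming finiteness for Jacobians of genus 2. Their theorem requires $\mathrm{Br}(X)/\mathrm{Br}(k)=0$ and a quintic which is irreducible or split. They announce work of Lyczak and Morgan on instances with nontrivial Brauer group. Most recently, Colliot-Thélène and Skorobogatov [CTS26] treated explicit families over $\mathbf Q$, using the announced proof of the Birch and Swinnerton-Dyer conjecture in Selmer corank at most 1.

We remove every restriction on the surface. The only assumption is:

> **(F)** Let $K/k$ be a finite extension of odd degree, and $J$ the Jacobian of a curve of genus 2 over $K$ with a rational Weierstrass point. If $\mathrm{Sel}_{2^\infty}(J)$ has corank 1, then $J(K)$ is infinite.

This follows from the finiteness of the groups $\text{Ш}(J)\{2\}$, which is the assumption of [MS].

**Theorem 1.2** — *Assume* (F). *Then Conjecture 1.1 holds for every del Pezzo surface of degree 4 over $k$.*

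Conic bundles with at most four singular geometric fibres and del Pezzo surfaces of degree at least 5 are already understood. The classification of minimal rational surfaces therefore gives:

**Corollary 1.3** — *Assume* (F). *If $X$ is a smooth projective geometrically rational surface over $k$ with $K_X^2\geq4$, then $X(k)$ is dense in $X(\mathbf A_k)^{\mathrm{Br}}$.*

We do not prove (F), and we cannot replace it by its analogue for elliptic curves. It is used only in the last paragraph of the paper. For smooth intersections of two quadrics in $\mathbf P^n$ with $n\geq5$, the Hasse principle is already known conditionally by [Wit07] and [MS], and unconditionally for $n\geq6$ by Heath-Brown [HB18] and Wei [Wei26].

As in [MS], we cover $X$ by a family of Kummer surfaces and select a fibre of odd degree. What is new is Theorem 2.1, on quadratic twists. Earlier theorems of this kind require the 2-torsion to be rational [SSD05, Hz19, BM25], or to satisfy irreducibility conditions [HS16, Mor25, MS]. Theorem 2.1 allows any Galois action on the 2-torsion and any nontrivial 2-covering.

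Following Morgan [Mor25], we make no attempt to shrink the 2-Selmer group, and prescribe the Cassels–Tate pairing on it instead. Morgan uses Frobenius elements without nonzero fixed 2-torsion points, and these need not exist here. Our substitute is to twist by two places at a time, chosen so that their effects on the Selmer rank cancel. Such twists move the Selmer classes into general position, except for a subspace of bounded dimension on which the Brauer–Manin condition gives what we need. One further place then adjusts the pairing.

Theorem 2.1 is stated in §2 and proved in §3. Theorem 1.2 is deduced in §4.

**Conventions.** We identify $\mu_2$ with $\mathbf F_2$. Quadratic characters $\chi_a$, Hilbert symbols, quadratic residue symbols and invariants of 2-torsion Brauer classes take values in $\mathbf F_2$. A bar denotes extension of scalars to an algebraic closure, and $\mathrm{Br}_1(V)=\mathrm{Ker}(\mathrm{Br}(V)\to\mathrm{Br}(\bar V))$. Cochains are continuous, and $\partial$ is their differential.

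## 2. Hypotheses, notation and statement of the theorem on twists

Let $K$ be a number field and $\Gamma=\mathrm{Gal}(\bar K/K)$. Let $A$ be an abelian variety of dimension $g\geq2$ over $K$, principally polarised by a symmetric line bundle defined over $K$. Put $M=A[2]$, with Weil pairing $\langle\cdot,\cdot\rangle$.

For $d\in K^*$ we identify $A^d[2]$ with $M$, so that the 2-Selmer group $\mathrm{Sel}(A^d)$ lies in $H^1(K,M)$. The twist $A^d$ inherits a polarisation of the same kind. Its Cassels–Tate pairing $\mathrm{CT}_{A^d}$ is therefore alternating [PS99].

For a place $v$ and $c\in K_v^*$, let $W_v^c\subset H^1(K_v,M)$ be the Kummer image of $A^c(K_v)$. It is maximal isotropic for the cup product. Put
$$W_v=W_v^1,\qquad \nu_v(c)=\dim W_v/(W_v\cap W_v^c).$$

Fix a nonzero class $\delta\in H^1(K,M)$, represented by a torsor $\Lambda$. Let $Y=(A\times\Lambda)/M$ be the corresponding 2-covering. It carries an involution with fixed locus $\Lambda$. Put $Y^\circ=Y\setminus\Lambda$ and $Z^\circ=Y^\circ/\pm1$. The Kummer variety $Z\supset Z^\circ$ is the quotient of the blow-up of $Y$ along $\Lambda$. The quadratic twist $Y^d$ is the 2-covering of $A^d$ attached to $\delta$, and has the same Kummer variety.

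Let $\Pi\subset\mathrm{Pic}(\bar Z)$ be the inverse image of $\mathrm{Pic}(\bar Z^\circ)[2]$. Let $\mathrm{Br}_\Pi(Z)\subset\mathrm{Br}_1(Z)$ consist of the classes whose image in $H^1(K,\mathrm{Pic}(\bar Z))$ comes from $H^1(K,\Pi)$.

Fix a finite Galois extension $L/K$ over which all points of $M$ and $\Lambda$ are defined. Put $H=\mathrm{Gal}(\bar K/L)$ and $G=\Gamma/H$. A class $x\in H^1(K,M)$ restricts to an equivariant homomorphism $H\to M$, written $h\mapsto x(h)$. Define a homomorphism $e\colon H\to\mathrm{End}(M)$ by
$$(h-1)a=e(h)(2a)\qquad(a\in A[4]).$$
Replacing $A$ by $A^d$ replaces $e$ by $e+\chi_d$. Hence the subspace $\mathfrak g=\mathbf F_2\cdot1+e(H)$ is the same for all twists.

We consider two conditions.

* **(I)** The space $\mathfrak g$ is spanned by its invertible elements. Together with the image of $G$, it generates the algebra $\mathrm{End}(M)$.
* **(P)** There are a place $w$ of $K$, totally split in $L$, and $c\in K_w^*$ such that $\nu_w(c)$ is odd.

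**Theorem 2.1** — *Suppose that* (I) *and* (P) *hold and that $Z(\mathbf A_K)^{\mathrm{Br}_\Pi(Z)}\neq\varnothing$. Then there exists $d\in K^*$ such that $\mathrm{Sel}_{2^\infty}(A^d)$ has corank 1, the torsor $Y^d$ is everywhere locally soluble, and its class lies in the divisible subgroup of $\text{Ш}(A^d)\{2\}$.*

If $A^d(K)$ is infinite, that divisible subgroup vanishes, and so $Y^d(K)\neq\varnothing$.

## 3. Proof of Theorem 2.1

The results of §§3.1–3.3 apply to every quadratic twist of $A$ as well as to $A$.

### 3.1. Local conditions and parity

Let $v$ be a finite, nondyadic place of good reduction. If $v(c)$ is even, then $W_v^c$ is the unramified subgroup.

**Lemma 3.1** — *Suppose that $v$ is totally split in $L$ and that $v(c)$ is odd. Let $\iota$ be an element of inertia generating tame inertia, and $\varphi$ a Frobenius lift fixing $\sqrt c$. Then*
$$W_v^c=\{z\ :\ z(\varphi)=e(\varphi)z(\iota)\}.$$
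*In particular $\nu_v(c)=2g$.*

*Proof* — The Kummer class of $T\in A^c(K_v)[2]=M$ is the homomorphism $h\mapsto(e(h)+\chi_c(h))T$. It sends $\iota$ to $T$ and $\varphi$ to $e(\varphi)T$. These $2^{2g}$ classes exhaust $W_v^c$, which has order $2^{2g}$. ∎

At such a place, if $z'$ is unramified, the tame symbol gives
$$\mathrm{inv}_v(z\cup z')=\langle z(\iota),z'(\varphi)\rangle.\tag{1}$$

We shall use the parity formula
$$\dim\mathrm{Sel}(A^d)\equiv\dim\mathrm{Sel}(A)+\sum_v\nu_v(d)\pmod 2.\tag{2}$$
It holds for all principally polarised abelian varieties [Mor19, §10]. Indeed, the $W_v^c$ are all Lagrangian for the same quadratic form of Poonen and Rains [PR12], so [KMR13, Theorem 3.9] applies.

### 3.2. Existence of auxiliary places

From now on, a finite set of places denoted by $S$ always contains the archimedean and dyadic places.

**Lemma 3.2** — *Let $F/K$ be a finite Galois extension unramified outside $S$. Let $\gamma\in\mathrm{Gal}(F/K)$, and let $d_v\in K_v^*$ for $v\in S$. Suppose that*
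$$\sum_{v\in S}(a,d_v)_v=\chi_a(\gamma)\qquad\text{for all }a\in K^*\cap F^{*2}.$$
*Then there are a place $p\notin S$, with Frobenius class that of $\gamma$, and $d\in K^*$ with the following properties. The quotient $d/d_v$ is a square for $v\in S$, and $p$ is the only place outside $S$ where $d$ has odd valuation.*

*Proof* — Let $K_S$ be the maximal multiquadratic extension of $K$ unramified outside $S$. Let $\rho\in\mathrm{Gal}(K_S/K)$ be the Artin image of the idèle $(d_v)_{v\in S}$. By hypothesis, $\rho$ and $\gamma$ agree on $F\cap K_S$. Choose $p$ with Frobenius $(\gamma,\rho)$ by Chebotarev's theorem.

The product of $(d_v)_{v\in S}$ and a uniformiser at $p$ has trivial Artin image in $\mathrm{Gal}(K_S/K)$. By class field theory it lies in $K^*\cdot\mathbf A_K^{*2}\cdot\prod_{v\notin S}\mathcal O_v^*$, which gives $d$. ∎

The next lemma adapts a pigeonhole argument that Khare, Larsen and Ramakrishna [KLR05] used to lift Galois representations.

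**Lemma 3.3** — *Let $F/K$ be a finite Galois extension containing $L$ and unramified outside $S$, and let $\gamma\in\mathrm{Gal}(F/L)$. There exist distinct places $p_1,p_2\notin S$ totally split in $L$, primes $\mathfrak p_i\mid p_i$ of $L$, and $\varpi\in L^*$ such that:*

1. *the Frobenius class of $\mathfrak p_i$ in $\mathrm{Gal}(F/L)$ is that of $\gamma$;*
2. *$\varpi$ has odd valuation exactly at $\mathfrak p_1$ and $\mathfrak p_2$;*
3. *$\varpi$ is a square at every place above $S\cup\{p_1,p_2\}$ other than $\mathfrak p_1$ and $\mathfrak p_2$.*

*Proof* — Enlarge $S$ so that the ring of $S$-integers of $L$ is principal. Consider the primes $\mathfrak p$ of this ring which lie over totally split places of $K$ and whose Frobenius class is that of $\gamma$. They have positive Dirichlet density. For each of them choose a generator $\pi_{\mathfrak p}$.

Define the *type* of $\mathfrak p$ to be the pair consisting of the class of $\pi_{\mathfrak p}$ in $\prod_{u\mid S}L_u^*/L_u^{*2}$ and the function
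$$s(\sigma)=\Big(\frac{\sigma\pi_{\mathfrak p}}{\mathfrak p}\Big),\qquad\sigma\in G\setminus\{1\}.$$
There are finitely many types. Fix one whose set of primes $\mathcal P$ has positive upper density, and let $s$ be its function.

Take $\mathfrak q_1,\dots,\mathfrak q_n\in\mathcal P$ over distinct places of $K$. The elements $\sigma\pi_{\mathfrak q_j}$ are independent modulo squares. Hence the primes $\mathfrak p$ of $L$ for which no $j$ satisfies
$$\Big(\frac{\sigma\pi_{\mathfrak q_j}}{\mathfrak p}\Big)=s(\sigma)\quad\text{for all }\sigma\neq1$$
have density $(1-2^{1-|G|})^n$. For large $n$ this is smaller than the upper density of $\mathcal P$. We obtain $\mathfrak p_1,\mathfrak p_2\in\mathcal P$ over distinct places of $K$, with generators $\pi_1,\pi_2$, such that $(\sigma\pi_1/\mathfrak p_2)=s(\sigma)$ for all $\sigma\neq1$.

The pairs $(\sigma\pi_1,\pi_1)$ and $(\sigma\pi_1,\pi_2)$ have the same Hilbert symbols above $S$. The product formula gives
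$$s(\sigma)+s(\sigma^{-1})=\Big(\frac{\sigma\pi_1}{\mathfrak p_2}\Big)+\Big(\frac{\sigma^{-1}\pi_2}{\mathfrak p_1}\Big).$$
Therefore $(\sigma\pi_2/\mathfrak p_1)=s(\sigma)$ for all $\sigma\neq1$ as well. The element $\varpi=\pi_1\pi_2$ has the required properties. ∎

### 3.3. Variation of the Cassels–Tate pairing

Let $x,y$ be cocycles representing elements of $\mathrm{Sel}(A)$. Their cup product is trivial everywhere locally, hence trivial. Choose a cochain $\omega=\omega_{x,y}\colon\Gamma\to\mathbf F_2$ with $\partial\omega=x\cup y$, that is,
$$\omega(\sigma\sigma')=\omega(\sigma)+\omega(\sigma')+\langle x(\sigma),\sigma y(\sigma')\rangle.\tag{3}$$

Formulas of the following kind are due to Smith [Smi16], Harpaz [Hz19] and Morgan [Mor25, §3].

**Lemma 3.4** — *Suppose that $A$ has good reduction outside $S$, and that $x,y,\omega$ factor through an extension unramified outside $S$. Let $d\in K^*$ be a square at all places of $S$, and let $p_1,\dots,p_m$ be the places where it has odd valuation. Suppose that the decomposition groups at the $p_i$ lie in $H$, and that $x$ and $y$ vanish on them. Then $x,y\in\mathrm{Sel}(A^d)$ and*
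$$\mathrm{CT}_{A^d}(x,y)=\mathrm{CT}_A(x,y)+\sum_i\omega(\mathrm{Frob}_{p_i}).$$

*Proof* — The first assertion is clear. For the second, recall the description of the pairing in [PS99, §12.2].

Lift $x$ to a cochain $\tilde x$ with values in $A[4]$. Since $H^3(K,\mathbf G_m)=0$, there is a cochain $\varepsilon$ with values in $\bar K^*$ such that $\partial\varepsilon=\partial\tilde x\cup y$. At each place $v$, lift $x$ to a cocycle $\xi_v$ with values in $A[4]$ whose class comes from $A(K_v)$. Then
$$\mathrm{CT}_A(x,y)=\sum_v\mathrm{inv}_v\big((\tilde x-\xi_v)\cup y-\varepsilon\big).$$

For $A^d$ we keep the same $\tilde x$. Its differential becomes $\partial\tilde x+\chi_d\cup x$, so we may replace $\varepsilon$ by $\varepsilon+\chi_d\cup\omega$. If $\xi'_v$ are the local lifts for $A^d$, the two pairings differ by
$$\sum_v\mathrm{inv}_v\big((\xi_v-\xi_v')\cup y+\chi_d\cup\omega\big).$$

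For $v\in S$ take $\xi'_v=\xi_v$, so that the term vanishes. For $v\notin S\cup\{p_1,\dots,p_m\}$ all the cochains are unramified, and the term again vanishes. At $p_i$ take $\xi_v=\xi'_v=0$. There $\omega$ is an unramified character and $\chi_d$ is ramified, so the term is $\omega(\mathrm{Frob}_{p_i})$. ∎

### 3.4. Admissible twists and the Brauer–Manin obstruction

For a quadratic twist $A'$ of $A$, put $\mathrm{Sel}_0(A')=\mathrm{Sel}(A')\cap H^1(G,M)$. We call $A'$ *admissible* if:

* $\delta\in\mathrm{Sel}_0(A')$;
* $\mathrm{CT}_{A'}(\delta,x)=0$ for all $x\in\mathrm{Sel}_0(A')$;
* $\dim\mathrm{Sel}(A')-\dim M^G$ is odd.

**Proposition 3.5** — *There exists an admissible twist.*

This is the fibration step of the method; compare [Hz19, §4.1].

*Proof* — The invertible functions on $\bar Z^\circ$ are constant. Consequently
$$\mathrm{Br}_1(Z^\circ)/\mathrm{Br}(K)=H^1(K,\mathrm{Pic}(\bar Z^\circ)),$$
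and likewise over each $K_v$. For the same reason, $D=\mathrm{Pic}(\bar Z^\circ)[2]$ equals $H^1(\bar Z^\circ,\mathbf F_2)$.

The fundamental group of $Z^\circ(\mathbf C)$ is $\pi_1(Y(\mathbf C))\rtimes\{\pm1\}$. Its inertia subgroups along the exceptional divisors are generated by the point reflections. Taking residues therefore identifies $D$, equivariantly, with the space of affine functions $\Lambda(\bar K)\to\mathbf F_2$. This gives an exact sequence
$$0\to\mathbf F_2\to D\to M\to0.\tag{4}$$
Here $1\in\mathbf F_2$ maps to the class of the double cover $Y^\circ\to Z^\circ$. The second map is pull-back to $\mathrm{Pic}(\bar Y)[2]=M$. Using the section $m\mapsto\langle m,\cdot-\lambda_0\rangle$, where $\lambda_0\in\Lambda(\bar K)$, one sees that the boundary map $H^1(K,M)\to H^2(K,\mathbf F_2)$ is $x\mapsto\delta\cup x$.

For every $x\in H^1(G,M)$ with $\delta\cup x=0$ in $H^2(K,\mathbf F_2)$, choose a lift $\hat x\in H^1(K,D)$. Let $w$ be the place in (P). Since $x$ vanishes at $w$, we can add a quadratic character to $\hat x$ so that $\hat x$ vanishes at $w$.

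Let $F$ be the fixed field of the intersection of the kernels of the homomorphisms $\hat x|_H$. It is finite and Galois over $K$, and $w$ is totally split in it. Choose a finite subgroup $B\subset\mathrm{Br}_1(Z^\circ)$ with two properties:

* its image in $H^1(K,\mathrm{Pic}(\bar Z^\circ))$ is the image of $H^1(\mathrm{Gal}(F/K),D)$;
* it contains $\chi_a\cup[Y^\circ]$ for every $a\in K^*\cap F^{*2}$.

At a place totally split in $F$, every element of $B$ becomes constant. Moreover $B\cap\mathrm{Br}(Z)\subset\mathrm{Br}_\Pi(Z)$, because $\mathrm{Pic}(\bar Z)/\Pi=\mathrm{Pic}(\bar Z^\circ)/D$.

Choose $S$ containing $w$, the places of bad reduction of $A$ and the places ramified in $F$. Take it so large that the étale cover $Y^\circ\to Z^\circ$ and the group $B$ extend over $\mathcal O_S$. By the Lang–Weil estimates, we may also assume that both unramified twists of $Y^\circ$ have an $\mathcal O_v$-point for each $v\notin S$.

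Harari's formal lemma ([Har94, Corollaire 2.6.1], in the form given in [Wit07, Conventions]) provides a finite set $S_1\supset S$ and points $Q_v\in Z^\circ(K_v)$, for $v\in S_1$, with
$$\sum_{v\in S_1}\mathrm{inv}_v\,\alpha(Q_v)=0\qquad(\alpha\in B).\tag{5}$$
Let $d_v\in K_v^*$ be such that $Q_v$ lifts to $Y^{d_v}$.

The point $Q_w$ can be changed freely without affecting (5). Since $\delta$ vanishes at $w$, every value of $d_w$ can occur. By (P) we may thus arrange that
$$\dim\mathrm{Sel}(A)-\dim M^G+\sum_{v\in S_1}\nu_v(d_v)\quad\text{is odd.}$$

Applied to the classes $\chi_a\cup[Y^\circ]$, equation (5) is the hypothesis of Lemma 3.2 for $S_1$ and $\gamma=1$. Let $d$ and $p$ be given by that lemma. The parity condition for $A^d$ follows from (2) and Lemma 3.1.

The twist of $Y^\circ$ by $d$ has points above the $Q_v$ for $v\in S_1$. It has a $K_p$-point because $\delta$ vanishes at $p$, and integral points at the remaining places. Hence $\delta\in\mathrm{Sel}(A^d)$.

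The resulting adelic point of $Y^d$ is orthogonal to the pull-back of $B$. Indeed, the places of $S_1$ contribute zero by (5), and integral points contribute zero. At $p$, each element of $B$ is constant and vanishes on $Z^\circ(\mathcal O_p)\neq\varnothing$.

Finally let $x\in\mathrm{Sel}_0(A^d)$. Then $\delta\cup x=0$, so some $\alpha\in B$ corresponds to $\hat x$. By purity, its pull-back belongs to $\mathrm{Br}_1(Y^d)$. By (4), this pull-back corresponds to the image of $x$ in $\text{Ш}(A^d)$. Manin's theorem [Sko01, Theorem 6.2.3] says that the sum of its invariants at any adelic point is $\mathrm{CT}_{A^d}(\delta,x)$. This pairing is therefore zero. ∎

### 3.5. Twisting by two places

Conditions (P) and $Z(\mathbf A_K)^{\mathrm{Br}_\Pi(Z)}\neq\varnothing$ will not be needed again, and (I) is invariant under twisting. We may therefore assume that $A$ is admissible. Write $\tau\colon M^G\to\mathrm{Sel}(A)$ for the Kummer map, so that $\tau(T)(h)=e(h)T$ for $h\in H$.

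Let $\gamma\in H$. Choose a finite Galois extension $F/K$ containing $L(A[4])$. We require that cocycles representing $\mathrm{Sel}(A)$, and cochains $\omega_{\delta,x}$ for $x\in\mathrm{Sel}_0(A)$, factor through $\mathrm{Gal}(F/K)$. Let $S$ contain the places of bad reduction and those ramified in $F$.

Apply Lemma 3.3 and put $d=N_{L/K}(\varpi)$. We call $A^d$ a *modification of $A$ along $\gamma$*. The element $d$ is a square at the places of $S$, and has odd valuation exactly at $p_1$ and $p_2$.

For $m\in M$ put $c(m)=\mathrm{Cores}_{L/K}(\chi_\varpi\otimes m)\in H^1(K,M)$. For $h\in H$ we have
$$c(m)(h)=r(h)m,\qquad\chi_d(h)=\mathrm{aug}(r(h)),\qquad\text{where }\ r(h)=\sum_{\sigma\in G}\chi_{\sigma\varpi}(h)\,\sigma\in\mathbf F_2[G]\tag{6}$$
and $\mathrm{aug}$ is the augmentation. The class $c(m)$ is trivial at the places of $S$ and unramified outside $\{p_1,p_2\}$.

Choose the decomposition group at $p_i$ above $\mathfrak p_i$, in such a way that the element $\varphi_i$ of Lemma 3.1 acts on $F$ as $\gamma$. Let $\iota_i$ be the corresponding inertia element. By Lemma 3.3(3), the class $c(m)$ restricts to $\chi_d\otimes m$ on this group. Thus
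$$c(m)(\varphi_i)=0,\qquad c(m)(\iota_i)=m.\tag{7}$$

**Lemma 3.6** — *The twist $A^d$ is admissible. The map $(x,m)\mapsto x+c(m)$ is an injection*
$$\{(x,m)\in\mathrm{Sel}(A)\times M\ :\ x(\gamma)=e(\gamma)m\}\longrightarrow\mathrm{Sel}(A^d).$$
*It is bijective if $e(\gamma)$ is invertible.*

*Proof* — The local conditions for $A$ and $A^d$ differ only at $p_1$ and $p_2$, where $H^1(G,M)$ restricts to zero. Hence $\mathrm{Sel}_0(A^d)=\mathrm{Sel}_0(A)$. In Lemma 3.4, applied to $\delta$ and $x\in\mathrm{Sel}_0(A)$, the two places both contribute $\omega_{\delta,x}(\gamma)$, so their contributions cancel. The parity of the Selmer rank is unchanged by (2) and Lemma 3.1. Thus $A^d$ is admissible.

By (7) and Lemma 3.1, the map is well defined and injective.

Let $z\in\mathrm{Sel}(A^d)$ and put $m_i=z(\iota_i)$. At $p_i$, the class $c(m)$ is congruent modulo $W_{p_i}^d$ to the unramified class with value $e(\gamma)m$ at $\varphi_i$. Since $W^d_{p_i}$ is isotropic, formula (1) and global reciprocity for $z\cup c(m)$ give
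$$\langle m_1+m_2,e(\gamma)m\rangle=0\qquad(m\in M).$$
If $e(\gamma)$ is invertible, then $m_1=m_2$. In that case $x=z-c(m_1)$ lies in $\mathrm{Sel}(A)$ and satisfies $x(\gamma)=z(\varphi_1)=e(\gamma)m_1$. ∎

**Proposition 3.7** — *After replacing $A$ by another admissible twist, and putting $N=\mathrm{Ker}(e)$, there is a decomposition $\mathrm{Sel}(A)=V_0\oplus V_1$ such that:*

1. *$\delta\in V_0$, the elements of $V_0$ vanish on $N$, and $\mathrm{CT}_A(\delta,V_0)=0$;*
2. *the evaluation map $N\to\mathrm{Hom}(V_1,M)$ is surjective;*
3. *$\dim V_1\geq\dim V_0+2g$.*

*Proof* — In any modification, the conjugates of $\varpi$ are independent modulo squares in $F$, as their valuations above $p_1$ show. Hence
$$H\to\mathrm{Gal}(F/L)\times\mathbf F_2[G],\qquad h\mapsto(h|_F,r(h)),\quad\text{is surjective.}\tag{8}$$
In particular, $e(H)=\mathfrak g$ holds after any modification.

By Lemma 3.6, a modification along $\gamma=1$ raises the Selmer rank by at least $2g$. So there is an admissible twist with $e(H)=\mathfrak g$ whose Selmer rank $n$ satisfies
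$$n\geq2\dim H^1(G,M)+6g.$$

For $h\in H$, let $\mathrm{ev}_h\in\mathrm{Hom}(\mathrm{Sel}(A),M)$ be evaluation at $h$. Put
$$\Omega=\{(\mathrm{ev}_h,e(h)):h\in H\}\subset\mathrm{Hom}(\mathrm{Sel}(A),M)\times\mathrm{End}(M).$$
Among the admissible twists with $e(H)=\mathfrak g$ and Selmer rank $n$, choose $A$ so that this group has maximal order.

Take $(f,a)=(\mathrm{ev}_\gamma,e(\gamma))\in\Omega$ with $a$ invertible, and modify $A$ along $\gamma$. Lemma 3.6 identifies the two Selmer groups through $x\mapsto x+c(a^{-1}f(x))$. By (6) and (8), the group attached to the new twist is
$$\Omega+\{(ra^{-1}f,\ \mathrm{aug}(r)):r\in\mathbf F_2[G]\}.$$
Maximality now yields
$$(f,a)\in\Omega,\ a\text{ invertible}\quad\Longrightarrow\quad(\sigma a^{-1}f,1)\in\Omega\ \text{ for all }\sigma\in G.\tag{9}$$

Let $\Omega_0=\{f:(f,0)\in\Omega\}$, which is the image of $N$. Given an invertible $a\in\mathfrak g$, choose $(f,a)\in\Omega$. For $f_0\in\Omega_0$, apply (9) to $(f,a)$ and to $(f+f_0,a)$, and subtract. This gives $\sigma a^{-1}f_0\in\Omega_0$.

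Thus $\Omega_0$ is stable under $G$ and under the invertible elements of $\mathfrak g$. By (I) it is an $\mathrm{End}(M)$-submodule of $\mathrm{Hom}(\mathrm{Sel}(A),M)$. It follows that $\Omega_0=\mathrm{Hom}(\mathrm{Sel}(A)/V_0,M)$, where $V_0$ is the space of Selmer classes vanishing on $N$. Any complement $V_1$ of $V_0$ satisfies assertion 2.

Let $x\in V_0$. Then $x(h)=\ell(e(h))$ for a linear map $\ell\colon\mathfrak g\to M$. Evaluating (9) at $x$ gives
$$\ell(1)=\sigma a^{-1}\ell(a)\qquad(\sigma\in G,\ a\in\mathfrak g\text{ invertible}).$$
Hence $T=\ell(1)$ lies in $M^G$, and $\ell(a)=aT$ for invertible $a$. By (I) this holds for all $a\in\mathfrak g$, so $x-\tau(T)$ vanishes on $H$. Therefore
$$V_0=\mathrm{Sel}_0(A)+\tau(M^G).$$
Since $\tau(M^G)$ lies in the radical of $\mathrm{CT}_A$, assertion 1 follows from admissibility. Finally $\dim V_0\leq\dim H^1(G,M)+2g$, which gives assertion 3. ∎

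### 3.6. End of the proof

Let $A$ be as in Proposition 3.7. Put $I=\sum_{\sigma\in G}(\sigma-1)M$. Its orthogonal complement is $M^G$. Write $V_1=V'\oplus V''$ with $\dim V''=\dim I$.

Choose a basis $x_1=\delta,x_2,\dots,x_a$ of $V_0$ and a basis $y_1,\dots,y_b$ of $V'$. Complete the latter to a basis $(y_i)$ of $V_1$ by a basis of $V''$. We have $b\geq a$, and the integer
$$a+b=\dim\mathrm{Sel}(A)-2g+\dim M^G$$
is odd.

Define an alternating form $\beta$ on $V_0\oplus V'$ as follows. On $V_0$ it equals $\mathrm{CT}_A$. It pairs $x_{i+1}$ with $y_i$ for $1\leq i<a$, and groups $y_a,\dots,y_b$ into hyperbolic pairs. All its other values on basis vectors are zero. The radical of $\beta$ is exactly $\langle\delta\rangle$.

Represent the basis vectors by cocycles, and extend this choice linearly. Choose $\omega_{x,y}$ as in (3) whenever $x$ precedes $y$ in the list $x_1,\dots,x_a,y_1,\dots,y_b$.

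**Lemma 3.8** — *There exists $\gamma\in[\Gamma,N]$ such that evaluation at $\gamma$ kills $V_0\oplus V'$ and maps $V''$ isomorphically onto $I$, and such that for all these pairs*
$$\omega_{x,y}(\gamma)=\beta(x,y)-\mathrm{CT}_A(x,y).$$

*Proof* — We first show that the vectors
$$\big((\sigma-1)m,\ \ x\mapsto\langle x(\sigma),\sigma m\rangle\big)\in M\times V_0^\vee\qquad(\sigma\in\Gamma,\ m\in M)\tag{10}$$
span $I\times V_0^\vee$. A pair $(m',x)\in M\times V_0$ annihilates them all if and only if $x(\sigma)=\sigma m'-m'$ for every $\sigma$. This means that $x=0$ and $m'\in M^G$, which proves the claim.

The subgroup $N=\mathrm{Gal}(\bar K/L(A[4]))$ is normal in $\Gamma$. Let $\sigma\in\Gamma$, $h\in N$ and $u=\sigma h\sigma^{-1}h^{-1}$. Every cocycle $y$ satisfies $y(u)=(\sigma-1)y(h)$. Applying (3) to both sides of $uh\sigma=\sigma h$ gives
$$\omega_{x,y}(u)=\langle x(\sigma),\sigma y(h)\rangle+\langle\sigma x(h),y(\sigma)\rangle+\langle x(u),y(h)\rangle.\tag{11}$$
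If $x\in V_0$, only the first term survives, and $\omega_{x,y}$ is additive on $N$. If also $y\in V_0$, then $\omega_{x,y}$ vanishes on $[\Gamma,N]$, as required.

Given $i$ and $m\in M$, Proposition 3.7 provides $h\in N$ with $y_i(h)=m$ and $y_j(h)=0$ for $j\neq i$. For such $h$, the values $y_i(u)$ and $\omega_{x_l,y_i}(u)$ are the components of (10). The corresponding values for $y_j$, $j\neq i$, vanish. By the spanning property, some product $\gamma_1$ of such commutators meets every requirement, except possibly those on $\omega_{y_i,y_j}$.

Fix $i<j\leq b$. Choose $h,h'\in N$ with $\langle y_i(h'),y_j(h)\rangle=1$, such that $h'$ kills the $y_l$ with $l\neq i$ and $h$ kills the $y_l$ with $l\neq j$. All our cocycles vanish on the commutator $[h',h]$. By (3) and (11), multiplying by it changes the value of $\omega_{y_i,y_j}$ and of none of the other cochains. A product of $\gamma_1$ with suitable commutators of this kind is the desired $\gamma$. ∎

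Choose a finite Galois extension $F\supset L(A[4])$ of $K$ through which all these cocycles and cochains factor. Let $S$ contain the places of bad reduction and those ramified in $F$. Every quadratic character vanishes on $\gamma$, so Lemma 3.2 applies with all $d_v=1$. It gives $d$ and a place $p$ with Frobenius $\gamma$.

Since $e(\gamma)=0$, Lemma 3.1 gives $W_p^d=\{z:z(\varphi)=0\}$. Let $\tau^d\colon M^G\to\mathrm{Sel}(A^d)$ be the Kummer map. It satisfies $\tau^d(T)(\iota)=T$.

Take $z\in\mathrm{Sel}(A^d)$. By reciprocity and (1), the element $z(\iota)$ is orthogonal to $x(\gamma)$ for every $x\in\mathrm{Sel}(A)$. These values fill out $I$, so $T=z(\iota)$ lies in $M^G$. The class $z-\tau^d(T)$ is then trivial at $p$. It therefore lies in $\mathrm{Sel}(A)$ and vanishes at $\gamma$. Conversely, every element of $\mathrm{Sel}(A)$ vanishing at $\gamma$ lies in $\mathrm{Sel}(A^d)$. Hence
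$$\mathrm{Sel}(A^d)=V_0\oplus V'\oplus\tau^d(M^G).$$
By Lemmas 3.4 and 3.8, the pairing $\mathrm{CT}_{A^d}$ restricts to $\beta$ on $V_0\oplus V'$. Its radical is thus $\langle\delta\rangle\oplus\tau^d(M^G)$.

The Cassels–Tate pairing on $\text{Ш}=\text{Ш}(A^d)\{2\}$ is alternating, and its kernel is the divisible subgroup. So $\text{Ш}\simeq(\mathbf Q_2/\mathbf Z_2)^s\times\Theta\times\Theta$ for a finite group $\Theta$. The radical of the pairing on $\mathrm{Sel}(A^d)$ is the inverse image of $\text{Ш}[2]\cap2\text{Ш}$. Comparing dimensions gives
$$1=\operatorname{rank}A^d(K)+s+2\dim(\Theta[2]\cap2\Theta).$$
The corank, which is $\operatorname{rank}A^d(K)+s$, therefore equals 1, and $\Theta[2]\cap2\Theta=0$. The image of $\delta$ lies in $\text{Ш}[2]\cap2\text{Ш}$, hence in the divisible subgroup. This proves Theorem 2.1. ∎

## 4. Application to del Pezzo surfaces of degree 4

### 4.1. The family of Kummer surfaces

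Let $X$ be a del Pezzo surface of degree 4 over $k$. By [MS, §2.1], there are a monic separable quintic $P\in k[t]$ and a unit $\lambda$ of $R=k[t]/(P)=k[\theta]$ such that $X\subset\mathbf P(R)$ is given by
$$\mathrm{Tr}_{R/k}\big(\lambda u^2/P'(\theta)\big)=\mathrm{Tr}_{R/k}\big(\theta\lambda u^2/P'(\theta)\big)=0.$$
By Euler's identities, these equations say that
$$\lambda u^2=q(\theta)\quad\text{for a polynomial }q\text{ of degree at most }2.\tag{12}$$

Put $M=(R_{R/k}\,\mu_2)/\mu_2$. Let $\delta\in H^1(k,M)=R^*/k^*R^{*2}$ be the class of $\lambda$, and $\Lambda$ a torsor representing it. If $\delta=0$, then (12) has a solution over $k$. We may therefore assume $\delta\neq0$. Fix a finite Galois extension $L/k$ splitting $P$ and $\Lambda$, with group $G$. Let $\theta_1,\dots,\theta_5\in L$ be the roots of $P$.

Let $U=\mathbf A^1_k\setminus\{P=0\}$. For $b\in U$, let $J_b$ be the Jacobian of $y^2=(t-b)P(t)$. The Weierstrass point $(b,0)$ provides a rational symmetric theta divisor. The points $T_i=(\theta_i,0)-(b,0)$ identify $J_b[2]$ with $M$, and satisfy $\langle T_i,T_j\rangle=1$ for $i\neq j$.

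Over any extension of the residue field of $b$, the Kummer map of $J_b^d$ is evaluation of $t-\theta$ on divisors, modulo squares and scalars [CF96, Ch. 6]. In particular, let $\Delta$ be an effective divisor of degree 2 on $y^2=d(t-b)P(t)$. Suppose that its push-forward by $t$ is the zero scheme of a quadratic polynomial $q$ prime to $(t-b)P$. Then the class of $\Delta$ minus the canonical class has Kummer image $q(\theta)$.

The torsor $\Lambda$ defines 2-coverings $Y_b$ of $J_b$, and a smooth family of Kummer surfaces $Z_b$ over $U$. Extend this family to a morphism $f\colon\mathcal Z\to\mathbf P^1_k$ with $\mathcal Z$ smooth and projective. Over $\bar k$ the exceptional divisors provide sections of $f$, so every geometric fibre has a component of multiplicity 1.

This family was introduced in [MS]. We give a direct proof of the two properties of it that we use.

**Lemma 4.1** — (i) *Let $K/k$ be a field extension, $b\in U(K)$ and $d\in K^*$. If $Y_b^d(K)\neq\varnothing$, then $X(K)\neq\varnothing$.*

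(ii) *There is a rational map $X\dashrightarrow\mathcal Z$ over $k$.*

*Proof* — (i) The generic point of $Y_b^d$ gives a generic point of $J_b^d$ with Kummer class $\delta$. It is represented by a divisor $\Delta$ as above, so (12) has a solution over $K(Y_b^d)$. The Lang–Nishimura lemma concludes.

(ii) The map $X\to\mathbf P^2$, $[u]\mapsto[q]$, is surjective. At the generic point of $X$, the roots $t_1,t_2$ of $q$ are therefore algebraically independent. The inverse of $P$ modulo $q$ has the form $d(t-b)$, with $d\neq0$ because $P(t_1)\neq P(t_2)$. The relation $(t_1-b)P(t_1)=(t_2-b)P(t_2)$ shows that $b$ is not constant, so $P(b)\neq0$.

The divisor $\{q=0,\ y=1\}$ on $y^2=d(t-b)P(t)$ gives a nonzero point of $J_b^d(k(X))$ with Kummer class $\delta$. This point lifts to a point of $Y_b^d$ which is not fixed by the involution. We obtain a $k(X)$-point of $\mathcal Z$. ∎

### 4.2. Specialisation of the Brauer classes

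**Lemma 4.2** — *After shrinking $U$, there is a finite subgroup $B\subset\mathrm{Br}(f^{-1}(U))$ with the following property. If $b\in U$ is a closed point whose residue field $K$ is linearly disjoint from $L$, then*
$$\mathrm{Br}_\Pi(Z_b)\subset B|_{Z_b}+\mathrm{Br}(K).$$

*Proof* — The geometric Picard group of a Kummer surface is torsion-free, and the sixteen exceptional curves are independent in it. By (4), $\Pi$ is a lattice in $\mathbf Q[\Lambda]$ which contains $\mathbf Z[\Lambda]$ with index $2^5$.

Let $\Pi_\eta$ be this lattice for the generic fibre. The Galois action on it factors through $G$. So $H^1(k,\Pi_\eta)=H^1(G,\Pi_\eta)$ is finite, and restriction to $K$ is bijective when $K$ is linearly disjoint from $L$.

After shrinking $U$, the inclusion of $\Pi_\eta$ in the geometric Picard group of the generic fibre extends to a morphism of étale sheaves $\Pi_\eta\to R^1f_*\mathbf G_m$ on $U$. We have $H^3(k(t),\mathbf G_m)=0$ [Har94, p. 241]. Shrinking $U$ again, the Leray spectral sequence therefore lifts the image of $H^1(k,\Pi_\eta)$ in $H^1(U,R^1f_*\mathbf G_m)$ to classes of $\mathrm{Br}(f^{-1}(U))$. Let $B$ be the finite group generated by one lift of each class.

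The specialisation map $\Pi_\eta\to\mathrm{Pic}(\bar Z_b)$ is the identity on $\mathbf Z[\Lambda]$. It is therefore injective, with image in the lattice $\Pi$ of $Z_b$. Both lattices contain $\mathbf Z[\Lambda]$ with index $2^5$, so the image is all of $\Pi$. The lemma follows from the functoriality of the spectral sequence. ∎

### 4.3. Verification of conditions (I) and (P)

Put $E_i=\langle\cdot,T_i\rangle T_i\in\mathrm{End}(M)$.

**Lemma 4.3** — *Let $K/k$ be finite and $b\in U(K)$. Let $w$ be a finite nondyadic place of $K$, with a $K$-embedding $KL\subset K_w$. Suppose that the $\theta_j$ are integral and pairwise distinct modulo $w$, and that $w(b-\theta_i)=1$. Then, for $A=J_b$, a generator $\iota$ of tame inertia satisfies $e(\iota)=E_i$. Moreover $\nu_w(c)=1$ for a nonsquare unit $c$.*

*Proof* — The element $e(\iota)T_j$ is the value at $\iota$ of the Kummer class of $T_j$. Modulo squares and scalars, this class has $l$-th coordinate $(\theta_j-\theta_l)(b-\theta_l)$ for $l\neq j$, and $j$-th coordinate $-P'(\theta_j)$. Taking valuations gives $e(\iota)T_j=T_i$ for $j\neq i$, and $e(\iota)T_i=0$. Hence $e(\iota)=E_i$.

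Let $K'=K_w(\sqrt c)$. The Kummer sequence of $A$ maps to the norm sequence
$$0\to A^c\to R_{K'/K_w}A\to A\to0.$$
It follows that $W_w\cap W_w^c$ is the Kummer image of the norms. Thus $\nu_w(c)=\dim A(K_w)/N_{K'/K_w}A(K')$.

The curve reduces to an irreducible curve with a single node, of thickness 2. So the component group of the Néron model of $A$ is $\mathbf Z/2$. By Lang's theorem and Hensel's lemma, $A(K_w)$ surjects onto this group, and every point reducing to the identity component is a norm from the unramified extension $K'$. The norm acts as zero on $\mathbf Z/2$. Hence $\nu_w(c)=1$. ∎

**Lemma 4.4** — *Any subspace $\mathfrak g\subset\mathrm{End}(M)$ containing $1,E_1,\dots,E_4$ is spanned by its invertible elements and generates $\mathrm{End}(M)$.*

*Proof* — The vectors $T_1,\dots,T_4$ form a basis of $M$, and $E_iE_j=\langle\cdot,T_j\rangle T_i$ for $i\neq j$. These products and the $E_i$ span $\mathrm{End}(M)$.

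The elements $1$ and $1+E_i$ are invertible, so each $E_i$ lies in the span of the invertible elements. Let $a\in\mathfrak g$. The polynomial $\det(a+\sum_{i=1}^4s_iE_i)$ has degree at most 1 in each $s_i$. Its coefficient of $s_1s_2s_3s_4$ is $\det(\sum_{i=1}^4E_i)\neq0$. It therefore takes a nonzero value on $\mathbf F_2^4$, so $a$ also lies in that span. ∎

### 4.4. Proof of Theorem 1.2

We use the fibration theorem for zero-cycles of Harpaz and Wittenberg [HW16], in the form given in [MS, Proposition 1.8].

**Theorem 4.5** — *Let $\mathcal Z$ be a smooth projective geometrically integral variety over $k$. Let $f\colon\mathcal Z\to\mathbf P^1_k$ be a morphism with geometrically integral generic fibre, every geometric fibre of which has a component of multiplicity 1. Let $U\subset\mathbf A^1_k$ be a dense open subset over which $f$ is smooth, and $B\subset\mathrm{Br}(f^{-1}(U))$ a finite subgroup. Put*
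$$B'=\big(B+f^*\mathrm{Br}(k(t))\big)\cap\mathrm{Br}(\mathcal Z).$$
*Let $(z_v)\in\mathcal Z(\mathbf A_k)^{B'}$, and let $\Sigma$ be a finite set of finite places at which $f(z_v)\in U$.*

*Then there is a closed point $b\in U$, with residue field $K$ of odd degree, such that $Z_b(\mathbf A_K)^B\neq\varnothing$. One may require that above each $v\in\Sigma$ there be a place $w$ of $K$, with $K_w=k_v$, at which $b$ is arbitrarily close to $f(z_v)$.*

The group $B'$ is finite modulo constants [HW16, Lemma 5.3].

By [SS91], it suffices to prove that $X(\mathbf A_k)^{\mathrm{Br}}\neq\varnothing$ implies $X(k)\neq\varnothing$. Take $U$ and $B$ as in Lemma 4.2.

The rational map of Lemma 4.1(ii) is defined outside a finite subset of $X$. By purity it pulls $\mathrm{Br}(\mathcal Z)$ back into $\mathrm{Br}(X)$. Since $\mathrm{Br}(X)/\mathrm{Br}(k)$ is finite, a point of $X(\mathbf A_k)^{\mathrm{Br}}$ can be moved off this finite subset. Its image $(z_v)$ lies in $\mathcal Z(\mathbf A_k)^{B'}$.

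Choose four distinct finite nondyadic places $v_1,\dots,v_4$ of $k$, with embeddings $L\subset k_{v_i}$. Avoiding finitely many places, we may assume that the $\theta_j$ are integral and pairwise distinct modulo each $v_i$. We may also assume that each element of $B'$ is constant on $\mathcal Z(k_{v_i})$.

As $\delta$ vanishes at $v_i$, every fibre over $U(k_{v_i})$ has a $k_{v_i}$-point. Replace $z_{v_i}$ by a point with $f(z_{v_i})\in U$ and $v_i(f(z_{v_i})-\theta_i)=1$. The adelic point remains orthogonal to $B'$.

Let $\Sigma$ consist of $v_1,\dots,v_4$ together with finitely many further places, unramified in $L$, whose Frobenius classes exhaust the conjugacy classes of $G$. At these further places, move $z_v$ slightly so that $f(z_v)\in U$. Theorem 4.5 gives $b$ and $K$.

The subgroup $\mathrm{Gal}(KL/K)$ meets every conjugacy class of $G$, so it equals $G$. By Lemma 4.2, the surface $Z_b$ has an adelic point orthogonal to $\mathrm{Br}_\Pi(Z_b)$. Lemmas 4.3 and 4.4 show that $J_b$ satisfies (I) and (P) with respect to $KL/K$. The class $\delta$ remains nonzero over $K$, since $[K:k]$ is odd.

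Theorem 2.1 now gives $d\in K^*$ such that $\mathrm{Sel}_{2^\infty}(J_b^d)$ has corank 1 and the class of $Y_b^d$ lies in the divisible subgroup of $\text{Ш}(J_b^d)\{2\}$.

By (F), the group $J_b^d(K)$ is infinite. Hence $Y_b^d(K)\neq\varnothing$, and Lemma 4.1(i) gives $X(K)\neq\varnothing$. The form $q_1+tq_2$ is thus isotropic over $K(t)$. As $[K:k]$ is odd, it is isotropic over $k(t)$ by Springer's theorem. The Amer–Brumer theorem [Bru78] then shows that $X(k)\neq\varnothing$. ∎
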